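\documentclass{amsart}
\usepackage{amssymb}
\usepackage{stmaryrd}
\usepackage{hyperref}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpb}{\overline{\mathbb{Q}}_p}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\db}[1]{\llbracket #1 \rrbracket}
\newcommand{\ang}[1]{\left\langle #1 \right\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
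\theoremstyle{plain}
\numberwithin{equation}{subsection}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\title[Rational components of eigenvarieties]{Finiteness of rational components of eigenvarieties for groups with discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a semisimple group over $\QQ$ that is split at $p$ and has discrete series at infinity. We prove that the eigenvariety of $G$ has finitely many irreducible components, up to Galois conjugation of classical points and passage to companion points. When $G$ is anisotropic, each equivalence class contains a positive proportion of all classical forms, including one whose weight is bounded in terms of $G$ alone. The proof shows that each class satisfies a Selberg trace formula of its own, with geometric side supported on rational conjugacy classes. No Galois representations are used.
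\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}

Eigenvarieties are rigid analytic spaces whose points are $p$-adic automorphic eigenforms of finite slope. The first example was the eigencurve of Coleman and Mazur \cite{CM98}. Emerton \cite{Eme06}, Urban \cite{Urb11}, and Hansen \cite{Han17} gave constructions for general reductive groups. Gulotta \cite{Gul19} and Johansson--Newton \cite{JN19} extended the last two across the boundary of weight space.

The global geometry of these spaces is poorly understood. Coleman and Mazur asked whether the eigencurve has finitely many irreducible components. Liu, Truong, Xiao, and Zhao \cite{LTXZ} proved this for $p \ge 11$ on the part where the residual representation is absolutely irreducible, and is reducible and very generic at $p$. Their proof depends on an explicit formula for the slopes, which has since been extended by Wang \cite{Wan26}. In higher rank there are bounds for Newton polygons \cite{Ye20}, but we know of no finiteness theorem for components in the literature.

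For applications, what matters is often whether one can travel from one component to another. Newton and Thorne \cite{NT21} do this on the $2$-adic eigencurve of tame level one, using the explicit description of its boundary due to Buzzard and Kilford \cite{BK05}. In a similar spirit, Khare \cite{Kha06} lowers the weight of a Galois representation by a chain of congruences, and Dieulefait \cite{Die12,Die15} adds Galois conjugation to the permitted moves.

In this paper, we will answer the question of Coleman and Mazur up to Galois conjugation and companion points, for semisimple groups of any type with discrete series.

Let $G$ be a connected semisimple group over $\QQ$ such that $G(\RR)$ has discrete series and $G_{\Qp}$ is split, with split maximal torus $T$ and Weyl group $W$. Fix a tame level. Let $\EE$ be the equidimensional eigenvariety defined by the Euler characteristic of overconvergent cohomology (Definition \ref{def:E}). If $G$ is anisotropic, it is the characteristic zero part of the eigenvariety of \cite{Urb11,Gul19}. If $G$ is isotropic, we keep the Eisenstein contribution that those papers subtract.

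A point of $\EE$ is a pair $(\theta,\delta)$, where $\theta$ is a system of Hecke eigenvalues away from $p$ and $\delta$ is a character of $T(\Qp)$. A classical eigenform of finite slope gives a triple $\xi=(\mu,\theta,\psi)$, where $\mu$ is a dominant algebraic weight and $\psi$ is a smooth character of $T(\Qp)$. Any triple of this shape, classical or not, has \emph{companion points}
\[ \xi_w = (\theta,(w\cdot\mu)\psi), \qquad w \in W, \]
which may or may not lie on $\EE$. On the eigencurve, these correspond to forms of weights $k$ and $2-k$ related by the $(k-1)$st power of the theta operator. The group $\Gal(\Qb/\QQ)$ acts on classical triples.

We say that two irreducible components of $\EE$ are \emph{linked} if they contain companion points of the same triple, or of Galois conjugate classical triples. A \emph{rational component} of $\EE$ is a class for the equivalence relation generated by linking. Each classical triple belongs to exactly one rational component.

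\begin{thm}[Theorem \ref{thm:finite}] \label{thm:introfinite}
The eigenvariety $\EE$ has finitely many rational components.
\end{thm}

We can say more about rational components that contain no Eisenstein series of regular weight and Iwahori level. We call these \emph{cuspidal}. If $G$ is anisotropic, then all rational components are cuspidal. Let $V_\mu$ be the irreducible representation of $G$ of highest weight $\mu$, and let $\chi_\mu$ be its character.

\begin{thm}[Theorem \ref{thm:cusp}] \label{thm:introcusp}
There are a finite set $\Lambda_G$ of regular weights and a positive integer $n_G$, independent of $p$ and of the tame level, such that every cuspidal rational component $\CC$ has the following properties.
\begin{enumerate}
\item It contains a cusp form of Iwahori level whose weight lies in $\Lambda_G$.
\item The number of its forms of Iwahori level and regular weight $\mu$, counted with multiplicity, is a quasi-polynomial in $\mu$. On average over $\mu$, this number is $a_\CC \dim V_\mu$, where $n_G a_\CC$ is a positive integer.
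\end{enumerate}
\end{thm}

So for anisotropic $G$, any one irreducible component leads to a positive proportion of all classical forms, no matter how large its slopes are. By using several primes, we will also show that the semistable forms on such a group come from finitely many of them (Corollary \ref{cor:level}).

Both theorems are consequences of a trace formula. For a Hecke operator $f$, let $\Theta_\CC(f,\chi_\mu)$ be the alternating trace of $f$ on the part of the classical cohomology of Iwahori level and weight $\mu$ that belongs to $\CC$. Let $\cc = \Spec \QQ[G]^G$ be the variety of semisimple conjugacy classes of $G$.

\begin{thm}[Theorem \ref{thm:trace}] \label{thm:introtrace}
For each Hecke operator $f$, there is a finite set $\Sigma_f \subset \cc(\QQ)$ with the following property. For every rational component $\CC$, there are rational numbers $a_s(\CC,f)$ such that
\[ \Theta_\CC(f,\chi_\mu) = \sum_{s \in \Sigma_f} a_s(\CC,f)\, \chi_\mu(s) \]
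for all dominant weights $\mu$.
\end{thm}

For the whole cohomology, this is the shape of the Lefschetz or Selberg trace formula. A single rational component is not given to us as the cohomology of any space, and the classes $s$ will not be obtained as fixed points.

\begin{rmk}
We do not prove that $\EE$ has finitely many irreducible components, since a rational component could contain infinitely many. Nor do we determine the rational components. By analogy with Maeda's conjecture, one might hope that they are separated by local invariants.
\end{rmk}

\subsection{Summary of the argument and outline of the paper}

It has been known since the work of Koike \cite{Koi75} that the trace formula implies $p$-adic continuity of traces in the weight; see also \cite{Mah08}. We will run this implication backwards.

The trace of a compact Hecke operator on any union of components of $\EE$ is an analytic function on weight space that remains bounded at the boundary. It is therefore a measure on $T(\Zp)$. Restrict this measure to a coset of a congruence subgroup of level $p^j$. For a rational component, the moments of the restriction can be written in terms of classical forms with nebentypus. They are rational numbers, and their heights grow exponentially at a rate that does not depend on $j$. They also satisfy congruences that improve with $j$. For large $j$, the product formula forces the restriction to be a single point mass at a rational conjugacy class.

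This proves Theorem \ref{thm:introtrace} for compact operators. To count forms we need $f=1$, which is not compact. For a prime $q \ne p$, however, the classical eigenvalues of a $U_p$ operator $u$ are $q$-adic units, so $u^{n!}$ tends to $1$ in the $q$-adic topology. The formulas for the operators $u^{n!}$ then show that the dimension function is a $q$-adic measure for almost every $q$. A second application of the product formula, using many primes at once, shows that it too has finite support. Thus the dimension functions of all rational components lie in one finite-dimensional space.

The rationality criteria in section \ref{sec:rational} are variants of the theorems of Borel--Dwork and P\'olya--Bertrandias \cite{Dwo60,Ami75}. The use of many primes goes back to work on congruence-preserving sequences \cite{Ruz71}. The idea that archimedean bounds on Galois conjugates make a $p$-adic family rigid appears in the work of Hida \cite{Hid11} on Hecke fields of ordinary families; see also \cite{Stu21}.

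Section \ref{sec:classical} collects estimates for classical eigenvalues. Section \ref{sec:eigen} defines the eigenvariety and its rational components. We prove the trace formula in section \ref{sec:trace} and the finiteness theorems in section \ref{sec:finite}.

\section{Rationality criteria} \label{sec:rational}

\subsection{Definitions}

In this section, $\QQ[Y] = \QQ[Y_1,\dotsc,Y_m]$, and $L \colon \QQ[Y] \to \QQ$ is a linear map. For $n \in \NN^m$, we write $|n|=\sum n_i$. The letter $v$ denotes a place of $\QQ$.

\begin{defn}
A \emph{growth rate} is a family $C=(C_v)$ of real numbers $C_v \ge 1$, almost all equal to $1$. We say that $L$ \emph{has growth $C$} if there is another such family $(A_v)$ with
\[ |L(Y^n)|_v \le A_v C_v^{|n|} \qquad \text{for all $v$ and $n$.} \]
\end{defn}

For $\varphi = \sum c_n Y^n$, set $\|\varphi\|_\infty = \sum |c_n| C_\infty^{|n|}$, and set $\|\varphi\|_\ell = \max |c_n|_\ell C_\ell^{|n|}$ for each prime $\ell$. These norms are submultiplicative. If $L$ has growth $C$, then $|L(\varphi)|_v \le A_v \|\varphi\|_v$.

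\begin{defn}
Let $q$ be a prime, and let $\Omega \subset \QQ_q^m$ be compact. We say that $L$ is \emph{carried by $\Omega$} if there is a constant $A$ such that $|L(\varphi)|_q \le A \sup_\Omega |\varphi|_q$ for all $\varphi$.
\end{defn}

\begin{defn}
We say that $L$ is \emph{atomic} if $L(\varphi) = \sum_{s \in \Sigma} a_s \varphi(s)$ for some finite set $\Sigma \subset \Qb^m$ and some $a_s \in \Qb^\times$. We call $\Sigma$ the \emph{support} of $L$.
\end{defn}

Evaluations at distinct points are linearly independent, so $\Sigma$ and the $a_s$ are unique. It follows that $\Sigma$ is Galois stable, and that $a_s$ is rational when $s$ is.

\begin{lem} \label{lem:support}
Suppose that $L$ is atomic and has growth $C$. If $s \in \QQ^m$ is in its support, then $|s_i|_v \le C_v$ for all $i$ and $v$. In particular, $s$ lies in a finite set that depends only on $C$.
\end{lem}
\begin{proof}
Choose $e \in \QQ[Y]$ that equals $1$ at $s$ and vanishes on the rest of the support. Then $|a_s s_i^k|_v = |L(eY_i^k)|_v \le A_v \|e\|_v C_v^k$ for all $k$.
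\end{proof}

\begin{lem} \label{lem:atomic}
Suppose that $L$ vanishes on an ideal $J$ of finite codimension and is carried by $\Omega \subset \QQ_q^m$. Then $L$ is atomic, and every embedding $\Qb \to \Qb_q$ maps its support into $\Omega$.
\end{lem}
\begin{proof}
Polynomials are dense in the space of continuous functions $\Omega \to \QQ_q$, so $L$ extends to a continuous linear form on this space. The extension vanishes on the closed ideal generated by $J$. That ideal consists of the functions that vanish on the finite set of zeros of $J$ in $\Omega$. Hence $L$ is a linear combination of evaluations at these zeros. The zeros are algebraic, and so are the coefficients, since they are the unique solution of a linear system over $\Qb$.
\end{proof}

\subsection{Applications of the product formula}

\begin{lem} \label{lem:product}
Suppose that $L$ has growth $C$. Let $\Pi$ be a nonempty finite set of primes, and suppose that $L$ is carried by $\Omega_q$ for each $q \in \Pi$. Define
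\[ N(\varphi) = \prod_{v \notin \Pi} \|\varphi\|_v \prod_{q \in \Pi} \sup_{\Omega_q} |\varphi|_q \,. \]
If there are nonconstant polynomials $Q_i \in \ZZ[Y_i]$ with $N(Q_i)<1$ for $1 \le i \le m$, then $L$ is atomic, and its support consists of common zeros of the $Q_i$.
\end{lem}
\begin{proof}
The products $Y^a Q^b$, with $0 \le a_i < \deg Q_i$ and $b \in \NN^m$, form a basis of $\QQ[Y]$. Those with $|b| \ge b_0$ span the ideal $(Q_1,\dotsc,Q_m)^{b_0}$. There is a constant $A$ such that
\[ \prod_v |L(Y^aQ^b)|_v \le A \prod_i N(Q_i)^{b_i} \,. \]
When $|b|$ is large, the right side is less than $1$, so $L(Y^aQ^b)=0$. Now apply Lemma \ref{lem:atomic} and its proof.
\end{proof}

Our first criterion uses a small disc at one prime.

\begin{prop} \label{prop:oneprime}
Let $C$ be a growth rate, let $p$ be a prime, and let $e \ge 0$ be an integer. There is a positive integer $j$, depending only on $C$, $p$, and $e$, with the following property. If $L$ has growth $C$ and is carried by $b+p^{j-e}\Zp^m$ for some $b \in p^{-e}\Zp^m$, then there is a point $s \in \QQ^m$ such that $L(\varphi) = L(1)\varphi(s)$ for all $\varphi$.
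\end{prop}
\begin{proof}
Take $j$ to be even. By the pigeonhole principle, for each $i$ there are integers $g_i,h_i$, not both zero, with $|g_i|,|h_i| \le p^{j/2}$ and $g_i p^e b_i \equiv h_i \pmod{p^j}$. Necessarily $g_i \ne 0$. Let $Q_i = g_i p^e Y_i - h_i$. Then $|Q_i|_p \le p^{-j}$ on $b+p^{j-e}\Zp^m$. With $\Pi = \{p\}$, we get
\[ N(Q_i) \le p^{-j/2} (p^e C_\infty+1) \prod_{\ell \ne p} C_\ell \,, \]
which is less than $1$ for large $j$. The $Q_i$ have exactly one common zero, and it is rational.
\end{proof}

It will be important that $j$ does not depend on the constants $A_v$. Our second criterion uses the unit disc at many primes.

\begin{prop} \label{prop:manyprimes}
Suppose that $L$ has growth $C$ and is carried by $\ZZ_q^m$ for almost all primes $q$. Then $L$ is atomic, with support in $\QQ^m$.
\end{prop}
\begin{proof}
Let $c = \prod_v C_v$. Since $\sum_q (\log q)/q$ diverges, we can choose a finite set $\Pi$ of primes as in the hypothesis with $\prod_{q \in \Pi} q^{1/(2q)} > c$. Let $n$ be a large integer, and set $e_q = \lfloor n/q \rfloor$.

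Consider the group of polynomials $Q \in \ZZ[y]$ of degree at most $n$. It has the basis $y(y-1)\dotsm(y-k+1)$, $0 \le k \le n$. The $k$th basis element takes values in $k!\,\ZZ_q \subseteq q^{\lfloor k/q \rfloor}\ZZ_q$ on $\ZZ_q$. So the condition $Q(\ZZ_q) \subseteq q^{e_q}\ZZ_q$ defines a subgroup of index at most $q^{r_q}$, where
\[ r_q = \sum_{k=0}^n \left(e_q - \lfloor k/q \rfloor\right) = \frac{q e_q(e_q+1)}{2} \le \frac{n(e_q+1)}{2} \,. \]
By the pigeonhole principle, some nonzero $Q$ satisfies this condition for all $q \in \Pi$ and has coefficients of absolute value at most $\prod_{q \in \Pi} q^{(e_q+1)/2}$. Then
\[ N(Q(Y_i)) \le (n+1) c^n \prod_{q \in \Pi} q^{(1-e_q)/2} \le (n+1) c^n \prod_{q \in \Pi} q^{1-n/(2q)} \,, \]
which is less than $1$ for large $n$. By the product formula, $Q$ is not constant. So $L$ is atomic by Lemma \ref{lem:product}.

By Lemma \ref{lem:atomic}, almost every prime splits completely in the number field generated by the coordinates of the points in the support. This field must be $\QQ$.
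\end{proof}

\section{Classical cohomology} \label{sec:classical}

\subsection{Preliminaries} \label{sec:prelim}

From now on, $G$ is a connected semisimple group over $\QQ$ such that $G(\RR)$ has discrete series and $G_{\Qp}$ is split. We fix embeddings of $\Qb$ into $\mathbb{C}$ and $\Qpb$.

Choose a split model of $G$ over $\Zp$, with a Borel subgroup $B=TN$. Let $X$ be the character lattice of $T$, and let $|\cdot|$ be a $W$-invariant norm on $X \otimes \RR$. Let $\Phi^+$ be the set of positive roots, let $\rho$ be half of their sum, and write $w\cdot\mu = w(\mu+\rho)-\rho$. We call $\mu \in X$ \emph{regular} if $\ang{\mu,\alpha^\vee}>0$ for all $\alpha \in \Phi^+$.

The dominant weights $\mu$ index the irreducible representations $V_\mu$ of $G_{\Qb}$. Thus $\Gal(\Qb/\QQ)$ acts on the dominant weights, with $\sigma\chi_\mu = \chi_{\sigma\mu}$. On $T$, the Weyl character formula reads
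\begin{equation} \label{eq:weyl}
\chi_\mu \Delta = \sum_{w \in W} (-1)^{l(w)} (w\cdot\mu), \qquad \Delta = \prod_{\alpha \in \Phi^+} (1-\alpha^{-1}) \,.
\end{equation}

The $\chi_\mu$ form a basis of the ring $\Qb[G]^G$ of class functions. For $\varphi = \sum c_\mu \chi_\mu$, put $\|\varphi\| = \sum |c_\mu| \dim V_\mu$; this norm is submultiplicative. We say that $\varphi$ is \emph{integral} if the $c_\mu$ are algebraic integers.

Choose integral generators $y_1,\dotsc,y_m$ of the $\QQ$-algebra $\QQ[G]^G$. They embed $\cc = \Spec\QQ[G]^G$ in affine $m$-space, so the definitions of section \ref{sec:rational} apply to linear forms on $\QQ[G]^G$. The support of an atomic form is then contained in $\cc$. There is a constant $B_0$ such that
\begin{equation} \label{eq:monomial}
\text{$y^n$ is integral, $\|y^n\| \le B_0^{|n|}$, and $y^n$ involves only $\chi_\mu$ with $|\mu| \le B_0|n|$.}
\end{equation}

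\subsection{Hecke action}

Let $I$ be the Iwahori subgroup of $G(\Zp)$ attached to $B$. Let $N_0 = N(\Zp)$, let $T_0 = T(\Zp)$, and let $T_j$ be the kernel of $T_0 \to T(\ZZ/p^j\ZZ)$. Fix a tame level $K^p = \prod_{\ell \ne p} K_\ell$, and let $K=K^pI$. We assume that $G(\QQ) \cap gKg^{-1}$ is torsionfree for all $g \in G(\Af)$. Let $S_G(K)$ be the locally symmetric space of level $K$. Its dimension $d$ is even.

Let $T^+$ (resp.\ $T^{++}$) be the set of $t \in T(\Qp)$ with $|\alpha(t)|_p \le 1$ (resp.\ $<1$) for all $\alpha \in \Phi^+$. Let $\HH^p$ be the tensor product of the $\ZZ$-valued spherical Hecke algebras at the primes $\ell \ne p$ where $K_\ell$ is hyperspecial. Set
\[ \HH = \HH^p \otimes \ZZ[T^+] \,, \]
and write $u_t$ for the element of $\HH$ corresponding to $t \in T^+$.

For a dominant weight $\mu$, the $\Qb$-vector space
\[ H^i(\mu) = \varinjlim_{K_p} H^i(S_G(K^pK_p),V_\mu^\vee) \]
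is an admissible representation of $G(\Qp)$. The algebra $\HH$ acts on $H^i(\mu)^{N_0}$, with $u_t$ acting as $\sum_{n \in N_0/tN_0t^{-1}} nt$.

\begin{defn}
A \emph{triple} $\xi=(\mu,\theta,\psi)$ consists of a dominant weight $\mu$, a homomorphism $\theta \colon \HH^p \to \Qpb$, and a smooth character $\psi \colon T(\Qp) \to \Qpb^\times$. It defines a character of $\HH$ by $\xi(f^p \otimes u_t) = \theta(f^p)\psi(t)$. Let $m(\xi)$ be the alternating sum of the dimensions of the generalized eigenspaces for this character in $H^i(\mu)^{N_0} \otimes \Qpb$.

We say that $\xi$ is \emph{classical} if $m(\xi) \ne 0$, and that it has \emph{level $j$} if $\psi$ is trivial on $T_j$. We refer to level $0$ as \emph{Iwahori level}.
\end{defn}

The generalized eigenspaces of level $j$ are fixed by an open compact subgroup of $G(\Qp)$ that depends only on $j$, and this subgroup is $I$ when $j=0$ \cite[\S 4.1]{Cas95}. In particular, they are finite-dimensional, and a classical triple takes values in $\Qb$. The local systems $V_\mu^\vee$ are permuted by $\Gal(\Qb/\QQ)$. So if $\xi$ is classical and $\sigma \in \Gal(\Qb/\QQ)$, then
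\begin{equation} \label{eq:galois}
m(\sigma\xi) = m(\xi), \qquad \text{where } \sigma\xi = (\sigma\mu,\sigma\circ\theta,\sigma\circ\psi) \,.
\end{equation}

\subsection{Bounds for eigenvalues}

For $f \in \HH$, let $S_f$ be a finite set of primes that contains the divisors of $p(p-1)$, and outside of which $f$ is the identity.

\begin{lem} \label{lem:bounds}
Let $f \in \HH$. There is a growth rate $(c_v)$, with $c_\ell=1$ for $\ell \notin S_f$, such that every classical triple $\xi$ of weight $\mu$, of any level, satisfies
\begin{enumerate}
\item $|\xi(f)| \le c_\infty^{1+|\mu|}$ in $\mathbb{C}$;
\item $|\xi(f)|_\ell \le c_\ell^{|\mu|}$ for every prime $\ell$ and every embedding $\Qb \to \Qb_\ell$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\setcounter{enumi}{2}
\item For each $j$, there is a constant $A(j)$ such that the sum of $|m(\xi)|$ over the triples of weight $\mu$ and level $j$ is at most $A(j) \dim V_\mu$.
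\item If $\xi$ is classical of Iwahori level, then the values of $\psi$ are units at all finite places not dividing $p$.
\end{enumerate}
\end{lem}
\begin{proof}
By \cite[Theorem 18]{Fra98}, the eigenvalues $\xi$ occur in an automorphic representation with the infinitesimal character of $V_\mu$. By \cite{Lan79}, this is a subquotient of a normalized induction $\Ind(\pi \otimes e^\nu)$. Here $\pi$ is a unitary cuspidal representation of a Levi subgroup, trivial on the identity component of the real points of its split center. Comparing infinitesimal characters gives $|\nu| = O(1+|\mu|)$. An element $g \in G(\Af)$ acts on the Hilbert space of the induction with norm at most $c(g)^{|\nu|}$, where $c(g)$ depends only on $g$. Since $f$ acts by a fixed linear combination of translations, this proves (1).

For (2), choose generators $\mu_i$ of the monoid of dominant weights. In each $V_{\mu_i}^\vee \otimes \Qb_\ell$, choose a lattice that is stable under the $\ell$-component of $K$. Any $V_\mu^\vee$ embeds in a tensor product of $O(|\mu|)$ of the $V_{\mu_i}^\vee$, and so inherits a stable lattice. An element $g \in G(\QQ_\ell)$ has norm at most $c(g)^{|\mu|}$ with respect to this lattice. So $f$, multiplied by a scalar of absolute value $c_\ell^{-|\mu|}$, preserves the image of integral cohomology. No scalar is needed if $f$ is the identity at $\ell$.

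Part (3) follows by computing cohomology with a finite cell complex. For (4), recall that $[ItI]$ is invertible in the Iwahori--Hecke algebra over $\ZZ[1/p]$. For $\ell \ne p$, both this operator and its inverse preserve the image of $\ell$-adic integral cohomology.
\end{proof}

\section{The eigenvariety and its rational components} \label{sec:eigen}

\subsection{Definition of the eigenvariety}

Let $\WW$ be the rigid space of continuous characters of $T_0$. For $\lambda \in \WW(\Qpb)$, let $H^i_\lambda$ be the overconvergent cohomology of $S_G(K)$ with coefficients in locally analytic distributions of weight $\lambda$. We normalize the Hecke action as in \cite{Eme06} and \cite[\S 4.2]{Gul19}, so that $u_t$ acts by $\lambda(t)$ for $t \in T_0$. A system of eigenvalues of finite slope is then a pair $x=(\theta,\delta)$, where $\delta$ is a character of $T(\Qp)$ extending $\lambda$ and $x(f^p \otimes u_t) = \theta(f^p)\delta(t)$. Let $m^\dagger(x)$ be the alternating sum of the dimensions of its generalized eigenspaces in the $H^i_\lambda$.

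We will use the following facts about Hansen's eigenvariety $\XX \to \WW$, which come from \cite[Theorem 1.1.2]{Han17} and its proof.
\begin{itemize}
\item The points of $\XX$ over $\lambda$ are the finite slope systems $x$ that occur in some $H^i_\lambda$. They satisfy $|x(f)|_p \le 1$ for $f \in \HH$.
\item For $t \in T^{++}$, the map $\XX \to \WW \times \mathbb{A}^1$ given by $x \mapsto (\lambda, x(u_t)^{-1})$ is finite.
\item There are coherent sheaves $\MM^i$ on $\XX$. Locally they are the cohomology of a bounded complex of finite projective modules over an affinoid of $\WW$, whose fiber at $\lambda$ computes the corresponding part of the $H^i_\lambda$.
\end{itemize}

For an irreducible component $Z$ of $\XX$ of dimension $\dim\WW$, let $m(Z)$ be the alternating sum of the generic lengths of the $\MM^i$ along $Z$.

\begin{defn} \label{def:E}
We define $\EE$ to be the union of the irreducible components $Z$ of $\XX$ such that $\dim Z = \dim\WW$ and $m(Z) \ne 0$. We give it the reduced structure.
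\end{defn}

Let $x \in \XX(\Qpb)$ have weight $\lambda$. After extending scalars, $x$ has a neighborhood $\VV$ that is finite over a ball $\UU \ni \lambda$ and contains no other point of weight $\lambda$. Let $e_Z(x)$ be the degree of $Z \cap \VV$ over $\UU$. It is positive if and only if $x \in Z$. For $x \notin \XX$, we set $e_Z(x)=0$. If $\CC$ is any set of irreducible components of $\EE$, we define
\[ m^\dagger_\CC(x) = \sum_{Z \in \CC} m(Z) e_Z(x) \,. \]

\begin{lem} \label{lem:total}
If $\CC$ contains every component of $\EE$ through $x$, then $m^\dagger_\CC(x) = m^\dagger(x)$.
\end{lem}
\begin{proof}
Over the completed local ring of $\WW$ at $\lambda$, the part of the finite slope complex that belongs to $x$ is a direct summand in the derived category. So it is a perfect complex. Its Euler characteristic is $m^\dagger(x)$ at the closed point and $\sum_Z m(Z)e_Z(x)$ at the generic point.
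\end{proof}

\subsection{Traces on unions of components}

Let $\CC$ be a set of irreducible components of $\EE$, and let $f = f^p \otimes u_t$ with $t \in T^{++}$. Define
\[ \tau_\CC(f,\lambda) = \sum_{x \text{ of weight } \lambda} m^\dagger_\CC(x)\, x(f) \,. \]
The sum converges in $\mathbb{C}_p$, since only finitely many $x$ of weight $\lambda$ have slope below a given bound.

\begin{prop} \label{prop:measure}
There is a bounded $\Qp$-valued measure $\kappa_{\CC,f}$ on $T_0$ such that $\tau_\CC(f,\lambda) = \int_{T_0} \lambda\, d\kappa_{\CC,f}$ for all $\lambda$.
\end{prop}
\begin{proof}
We have $|\tau_\CC(f,\lambda)|_p \le 1$, and the ring of bounded analytic functions on $\WW$ is $\Zp\db{T_0}[1/p]$. So it suffices to prove that $\tau_\CC(f,\cdot)$ is analytic. We may assume that the $m(Z)$ for $Z \in \CC$ all have the same sign. Since $pf = u_t(1+pf^p) - u_t$, we may also replace $f$ with an operator $g = u_t(1+pf')$, where $f' \in \HH^p$.

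The map $\XX \to \WW \times \mathbb{A}^1$ defined by $g^{-1}$ is finite. Indeed, the product of an affinoid and a closed disc centered at $0$ has the same preimage under this map as under the one defined by $u_t^{-1}$. The two maps of affinoids have the same reduction, so we may apply \cite[\S 6.3.5]{BGR84}.

The pushforward of $\sum_{Z \in \CC} |m(Z)|\,[Z]$ is therefore an effective divisor on $\WW \times \mathbb{A}^1$ that misses the zero section. Such a divisor is defined by a unique entire series $F$ with constant term $1$. To see this, note that it is principal on the product of a closed polydisc and a closed disc of radius $r$. Generators with constant term $1$ converge as $r \to \infty$, and the limits over different polydiscs agree because an entire unit is constant.

At a weight $\lambda$, the series $F(U)$ specializes to $\prod_x (1-x(g)U)^{|m^\dagger_\CC(x)|}$. Hence $\pm\tau_\CC(g,\cdot)$ is the coefficient of $U$ in $F$.
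\end{proof}

\begin{lem} \label{lem:nonzero}
If $\CC$ is nonempty, then $\kappa_{\CC,f} \ne 0$ for some $f = f^p \otimes u_t$ with $t \in T^{++}$.
\end{lem}
\begin{proof}
Choose a point $x_0$ that lies on a member of $\CC$ and on no other component of $\EE$. Then $m^\dagger_\CC(x_0) \ne 0$. Let $\lambda$ be its weight, and fix $t \in T^{++}$. If all of the measures vanish, then for every $h \in \HH$, the meromorphic function
\[ \sum_{x \text{ of weight } \lambda} \frac{m^\dagger_\CC(x)\,x(h)\,x(u_t)U}{1-x(u_t)U} \]
has Taylor series zero. Taking the residue at $U=x_0(u_t)^{-1}$ gives a nontrivial linear relation among finitely many distinct characters of $\HH$, which is impossible.
\end{proof}

\subsection{Rational components}

The \emph{companion points} of a triple $\xi=(\mu,\theta,\psi)$ are the systems $\xi_w = (\theta,(w\cdot\mu)\psi)$ for $w \in W$. The locally analytic BGG resolution gives the following formula of Urban; see \cite[\S\S 3.3, 4.5]{Urb11} and \cite{Jon11}. For every triple $\xi$, of any level,
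\begin{equation} \label{eq:bgg}
m(\xi) = \sum_{w \in W} (-1)^{l(w)} m^\dagger(\xi_w) \,.
\end{equation}

\begin{defn}
Two irreducible components of $\EE$ are \emph{linked} if they contain companion points of triples $\xi$ and $\xi'$, respectively, where either $\xi'=\xi$, or $\xi$ is classical and $\xi'$ is a Galois conjugate of $\xi$. A \emph{rational component} is a class for the equivalence relation generated by linking.

A triple $\xi$ \emph{belongs to} a rational component $\CC$, written $\xi \in \CC$, if one of its companion points lies on a member of $\CC$.
\end{defn}

A triple belongs to at most one rational component. By \eqref{eq:bgg} and Lemma \ref{lem:total}, a classical triple belongs to exactly one, and its Galois conjugates belong to the same one. The same two statements give, for every triple $\xi$ and every rational component $\CC$,
\begin{equation} \label{eq:bggC}
\sum_{w \in W} (-1)^{l(w)} m^\dagger_\CC(\xi_w) = \begin{cases} m(\xi), & \xi \in \CC, \\ 0, & \xi \notin \CC. \end{cases}
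\end{equation}

\begin{lem} \label{lem:integral}
Let $\CC$ be a rational component, and let $f=f^p \otimes u_t$ with $t \in T^{++}$. For any dominant weight $\mu$ and any finite order character $\epsilon$ of $T_0$,
\[ \sum_{\substack{\xi=(\mu,\theta,\psi) \in \CC \\ \psi|_{T_0} = \epsilon}} m(\xi)\,\xi(f) = \int_{T_0} \epsilon(z)\, (\chi_\mu\Delta)(t^{-1}z)\, d\kappa_{\CC,f}(z) \,. \]
\end{lem}
\begin{proof}
As $\xi$ runs over all triples of weight $\mu$ with $\psi|_{T_0}=\epsilon$, the point $\xi_w$ runs over all finite slope systems of weight $(w\cdot\mu)\epsilon$. Moreover, $\xi(f) = (w\cdot\mu)(t^{-1})\,\xi_w(f)$. By \eqref{eq:bggC}, the left side equals
\begin{equation} \label{eq:alternating}
\sum_{w \in W} (-1)^{l(w)} (w\cdot\mu)(t^{-1})\, \tau_\CC(f,(w\cdot\mu)\epsilon) \,.
\end{equation}
Now apply Proposition \ref{prop:measure} and \eqref{eq:weyl}.
\end{proof}

\section{The trace formula} \label{sec:trace}

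Let $\CC$ be a rational component. For $f \in \HH$, define a $\Qb$-linear form $\Theta_\CC(f,\cdot)$ on $\Qb[G]^G$ by
\[ \Theta_\CC(f,\chi_\mu) = \sum_{\xi} m(\xi)\,\xi(f) \,, \]
where the sum is over the classical triples $\xi \in \CC$ of weight $\mu$ and Iwahori level.

\subsection{Compact operators}

\begin{prop} \label{prop:compact}
Let $f = f^p \otimes u_t$ with $t \in T^{++}$. There are finitely many $s \in \cc(\QQ)$ and $a_s \in \QQ$ such that $\Theta_\CC(f,\varphi) = \sum_s a_s \varphi(s)$ for all $\varphi$. For $q \notin S_f$, the numbers $a_s$ and $y_i(s)$ are $q$-integral.
\end{prop}
\begin{proof}
For $j \ge 1$ and $z_0 \in T_0$, define a linear form $L_{j,z_0}$ on $\Qb[G]^G$ by
\[ L_{j,z_0}(\chi_\mu) = \frac{1}{[T_0:T_j]} \sum_{\xi} m(\xi)\,\xi(f)\,\psi(z_0)^{-1} \,, \]
where the sum is over the classical triples $\xi = (\mu,\theta,\psi) \in \CC$ of weight $\mu$ and level $j$. By orthogonality of characters,
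\[ \Theta_\CC(f,\cdot) = \sum_{z_0 \in T_0/T_j} L_{j,z_0} \,. \]
We will apply Proposition \ref{prop:oneprime} to each summand.

First, the set of classical triples in $\CC$ is Galois stable. By \eqref{eq:galois}, the form $L_{j,z_0}$ commutes with $\Gal(\Qb/\QQ)$, so it maps $\QQ[G]^G$ to $\QQ$.

Next, $\psi(z_0)$ is a root of unity. So Lemma \ref{lem:bounds} and \eqref{eq:monomial} give
\begin{equation} \label{eq:growth}
\begin{split}
|L_{j,z_0}(y^n)|_\infty & \le A(j)\, c_\infty \left(B_0\, c_\infty^{B_0}\right)^{|n|}, \\
|L_{j,z_0}(y^n)|_\ell & \le \left|[T_0:T_j]\right|_\ell^{-1} c_\ell^{B_0|n|} \,.
\end{split}
\end{equation}
Thus $L_{j,z_0}$ has growth $C$, for a growth rate $C$ that is independent of $j$ and $z_0$.

Finally, Lemma \ref{lem:integral} and Fourier inversion on $T_0/T_j$ give
\begin{equation} \label{eq:coset}
L_{j,z_0}(\varphi) = \int_{z_0T_j} (\varphi\Delta)(t^{-1}z)\, d\kappa_{\CC,f}(z) \,.
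\end{equation}
The functions $z \mapsto y_i(t^{-1}z)$ are Laurent polynomials over $\Qp$. Choose $e \ge 0$ so that their coefficients lie in $p^{-e}\Zp$. Then \eqref{eq:coset} shows that $L_{j,z_0}$ is carried by $b+p^{j-e}\Zp^m$, where $b = y(t^{-1}z_0) \in p^{-e}\Zp^m$.

Neither $C$ nor $e$ depends on $j$, so we may choose $j$ as in Proposition \ref{prop:oneprime}. Then $L_{j,z_0}(\varphi) = a\,\varphi(s)$, where $a = L_{j,z_0}(1)$ and $s$ is rational. We discard the cosets with $a=0$. If $q \notin S_f$, then $q$ does not divide $[T_0:T_j]$, and \eqref{eq:growth} gives $|a\,y^n(s)|_q \le 1$ for all $n$. Hence $a$ and the $y_i(s)$ are $q$-integral.
\end{proof}

\begin{rmk}
Since $t \in T^{++}$, the map $z \mapsto t^{-1}z$ embeds $T_0$ in $\cc(\Qp)$, and $\Delta(t^{-1}z)$ is a unit. So each $s$ in the support is the class of $t^{-1}z_s$ for a unique $z_s \in T_0$, and \eqref{eq:coset} gives
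\[ \tau_\CC(f,\lambda) = \sum_s \frac{a_s\,\lambda(z_s)}{\Delta(t^{-1}z_s)} \]
for every weight $\lambda$. This is an analogue of Koike's formula for a single rational component.
\end{rmk}

\subsection{Arbitrary operators}

\begin{thm} \label{thm:trace}
Let $f \in \HH$. There is a finite set $\Sigma_f \subset \cc(\QQ)$ such that, for every rational component $\CC$, there are $a_s(\CC,f) \in \QQ$ with
\[ \Theta_\CC(f,\varphi) = \sum_{s \in \Sigma_f} a_s(\CC,f)\,\varphi(s) \qquad \text{for all } \varphi \in \Qb[G]^G \,. \]
\end{thm}
\begin{proof}
As in the previous proof, $\Theta_\CC(f,\cdot)$ maps $\QQ[G]^G$ to $\QQ$. It has growth $C$ for a growth rate $C$ that depends on $f$ but not on $\CC$.

Fix $t \in T^{++}$ and a prime $q \notin S_f$. For $n \ge 1$, the operator $fu_t^{n!}$ is a sum of operators of the kind treated in Proposition \ref{prop:compact}, all of which are the identity outside $S_f$. Therefore
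\[ |\Theta_\CC(fu_t^{n!},\varphi)|_q \le \sup_{\ZZ_q^m} |\varphi|_q \qquad \text{for all } \varphi \in \QQ[Y] \,. \]
For fixed $\varphi$, only finitely many classical triples contribute to the left side. For each of them, $\psi(t)$ is a unit in a finite extension of $\QQ_q$ by Lemma \ref{lem:bounds}(4), so $\psi(t)^{n!} \to 1$. Letting $n \to \infty$, we obtain
\[ |\Theta_\CC(f,\varphi)|_q \le \sup_{\ZZ_q^m} |\varphi|_q \,. \]

So $\Theta_\CC(f,\cdot)$ is carried by $\ZZ_q^m$ for all $q \notin S_f$. By Proposition \ref{prop:manyprimes}, it is atomic with rational support. By Lemma \ref{lem:support}, the support lies in a finite set that depends only on $C$.
\end{proof}

\section{Finiteness of rational components} \label{sec:finite}

\subsection{Preliminaries}

We first check that every rational component contains classical triples of Iwahori level.

\begin{lem} \label{lem:deep}
Let $\CC$ be a rational component, and let $\mu'$ be a regular weight. There are $\mu_0 \in X$, $t \in T^{++}$, and $c>0$ with the following property. For all large $n$, $\CC$ contains a classical triple $(\mu_n,\theta,\psi)$ of Iwahori level, where
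\[ \mu_n = \mu_0 + (p-1)p^n\mu', \qquad |\mu_n(t)\psi(t)|_p \ge c \,. \]
\end{lem}
\begin{proof}
Choose $f = f^p \otimes u_t$ as in Lemma \ref{lem:nonzero}. The algebraic characters span a dense subspace of the continuous functions on $T_0$, so $\tau_\CC(f,\mu_0) \ne 0$ for some $\mu_0 \in X$. For large $n$, the weight $\mu_n$ is regular, and \eqref{eq:alternating} gives
\[ \mu_n(t)\,\Theta_\CC(f,\chi_{\mu_n}) = \sum_{w \in W} (-1)^{l(w)} (\mu_n - w\cdot\mu_n)(t)\,\tau_\CC(f,w\cdot\mu_n) \,. \]
For $w \ne 1$, the weight $\mu_n - w\cdot\mu_n$ is a sum of positive roots whose number tends to infinity. So the terms with $w \ne 1$ tend to zero $p$-adically. Since $\mu_n \to \mu_0$ uniformly on $T_0$, the right side tends to $\tau_\CC(f,\mu_0)$. As $|\theta(f^p)|_p \le 1$ for classical triples, we may take $c = |\tau_\CC(f,\mu_0)|_p$.
\end{proof}

\begin{lem} \label{lem:fixedf}
For each $f \in \HH$, only finitely many rational components $\CC$ have $\Theta_\CC(f,\cdot) \ne 0$.
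\end{lem}
\begin{proof}
Choose a finite set $\Lambda$ of dominant weights such that the $\chi_\mu$, $\mu \in \Lambda$, span the functions on $\Sigma_f$. If $\Theta_\CC(f,\cdot) \ne 0$, then Theorem \ref{thm:trace} shows that $\CC$ contains a classical triple of Iwahori level with weight in $\Lambda$. There are finitely many such triples, and each belongs to only one rational component.
\end{proof}

Let $\Sigma_G \subset \cc(\QQ)$ be the set of rational classes of finite order. At such a class, the $y_i$ take integer values of absolute value at most $B_0$. So $\Sigma_G$ is finite.

\begin{lem} \label{lem:torsion}
The support of $\Theta_\CC(1,\cdot)$ is contained in $\Sigma_G$.
\end{lem}
\begin{proof}
Let $s$ be in the support, with coefficient $a_s$. Choose $e \in \QQ[G]^G$ that equals $1$ at $s$ and vanishes on the rest of the support. Represent $s$ by $\gamma \in T(\Qpb)$, and let $\beta \in X$. The numbers $(w\beta)(\gamma)$ are algebraic.

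Let $o_k$ be the class function whose restriction to $T$ is $\sum_{w} (w\beta)^k$. By \eqref{eq:weyl}, it is a signed sum of at most $|W|$ characters $\chi_\mu$ with $|\mu| = O(k)$. We have
\[ a_s \sum_{w \in W} (w\beta)(\gamma)^k = \Theta_\CC(1,e\,o_k) \,. \]
The numbers $\Theta_\CC(1,\chi_\mu)$ are integers of size $O(\dim V_\mu)$. So as $k \to \infty$, the right side has bounded denominator and grows polynomially in every complex embedding. It follows that $\beta(\gamma)$ has absolute value at most $1$ at every place. By Kronecker's theorem, it is a root of unity.
\end{proof}

\subsection{Cuspidal components}

\begin{defn}
A rational component is \emph{cuspidal} if none of its classical triples of regular weight and Iwahori level occurs in the cohomology of the Borel--Serre boundary.
\end{defn}

In regular weight, interior cohomology is cuspidal and is concentrated in degree $d/2$; see \cite[\S 5.3]{LS04} and \cite[Theorem III.5.1]{BW00}. So if $\CC$ is cuspidal and $\mu$ is regular, then
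\[ D_\CC(\mu) = (-1)^{d/2}\,\Theta_\CC(1,\chi_\mu) \]
is the dimension of the part of $H^{d/2}(S_G(K),V_\mu^\vee)$ that belongs to $\CC$.

\begin{thm} \label{thm:cusp}
There are a finite set $\Lambda_G$ of regular weights and a positive integer $n_G$, depending only on $G$, such that every cuspidal rational component $\CC$ has the following properties.
\begin{enumerate}
\item $D_\CC(\mu)>0$ for some $\mu \in \Lambda_G$.
\item The function $D_\CC$ is a quasi-polynomial, and there is a positive number $a_\CC \in n_G^{-1}\ZZ$ such that
\[ \sum_{|\mu| \le R} D_\CC(\mu) \sim a_\CC \sum_{|\mu| \le R} \dim V_\mu \qquad (R \to \infty) \,, \]
where the sums are over regular weights.
\end{enumerate}
If $G$ is anisotropic, then $\EE$ has at most $n_G\,|\chi(S_G(K))|$ rational components.
\end{thm}
\begin{proof}
By Theorem \ref{thm:trace} and Lemma \ref{lem:torsion}, we can write
\[ D_\CC(\mu) = \sum_{s \in \Sigma_G} a_s\,\chi_\mu(s), \qquad a_s \in \QQ \,. \]
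Choose $\Lambda_G$ so that the vectors $(\chi_\mu(s))_{s \in \Sigma_G}$ for $\mu \in \Lambda_G$ have the same span as those for all regular $\mu$. By Lemma \ref{lem:deep}, $D_\CC$ is positive at some regular weight. This proves (1).

Let $\gamma \in T(\Qpb)$ represent $s \in \Sigma_G$. Expanding \eqref{eq:weyl} around $\gamma$ gives
\[ \chi_\mu(s) = \sum_{w \in W} F_{s,w}(\mu)\,\mu(w^{-1}\gamma) \,, \]
where the $F_{s,w}$ are polynomials of degree at most $|\Phi^+|$. If $s \ne 1$, then $\mu \mapsto \mu(w^{-1}\gamma)$ is a nontrivial character of $X$ of finite order. Let $k$ be a common multiple of these orders. Then $D_\CC$ agrees with a polynomial $F_b$ on each coset $b \in X/kX$, and
\[ \frac{1}{[X:kX]} \sum_b F_b(\mu) = a_1 \dim V_\mu \]
as polynomials in $\mu$.

The $F_b$ are not all zero. Let $r$ be the largest of their degrees. Each $F_b$ is nonnegative on the regular weights in $b$, so its homogeneous part of degree $r$ is nonnegative on the dominant cone. These parts therefore cannot cancel. Hence $a_1>0$, and the asymptotic formula holds with $a_\CC = a_1$.

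Choose $e \in \QQ[G]^G$ that equals $1$ at the identity and vanishes on the rest of $\Sigma_G$. Choose $n_G$ so that $n_Ge$ is integral. Then $n_G a_\CC = \pm\Theta_\CC(1,n_Ge)$ is an integer, which completes the proof of (2).

Finally, $\sum_\CC \Theta_\CC(1,\chi_\mu) = \chi(S_G(K)) \dim V_\mu$. If $G$ is anisotropic, then every rational component is cuspidal, so $\sum_\CC a_\CC \le |\chi(S_G(K))|$.
\end{proof}

\begin{ex}
Let $G$ be the unit group of a definite quaternion algebra over $\QQ$, modulo its center. Then $\cc$ is a line, and $\Sigma_G$ consists of the five classes of orders $1,2,3,4,6$. The character attached to forms of weight $2k+2$ is a polynomial of degree $k$ on $\cc$. So for every $p$ at which the algebra splits and every tame level, each rational component contains a form of Iwahori level and weight at most $10$.
\end{ex}

\subsection{Eisenstein contributions}

When $\CC$ is not cuspidal, there may be cancellation in $\Theta_\CC(1,\cdot)$. We will instead use Hecke operators that detect the Eisenstein series with the largest exponent.

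Fix a minimal parabolic subgroup $P_0$ of $G$ over $\QQ$ and a Levi subgroup of it. For a standard parabolic $P$ with Levi $M$, let $A_M$ be the maximal $\QQ$-split torus in the center of $M$, and let $\fa_M = X_*(A_M) \otimes \RR$. Choose a maximal torus of the Levi of $P_0$ over $\Qb$, and a Borel subgroup between this torus and $P_0$. Using the Killing form, we may then regard $\fa_M$ as a subspace of $X \otimes \RR$. The positive chamber of $\fa_M$ is a face of the dominant cone, and it determines $P$.

Let $W^P$ be the set of minimal length representatives for $W_M \backslash W$. Let $\mu \mapsto \mu^*$ be the linear involution with $V_{\mu^*} = V_\mu^\vee$. For $w \in W^P$, let $\nu_{P,w}(\mu)$ be the orthogonal projection of $-w\mu^*$ to $\fa_M$. We say that $\mu$ is \emph{general} if no $\nu_{P,w}(\mu)$ is orthogonal to a root of $A_M$ in the unipotent radical of $P$.

\begin{prop}[Franke] \label{prop:franke}
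Suppose that $\mu$ is regular and $\mu+\rho$ is general. As virtual $\HH$-modules over $\mathbb{C}$,
\[ \sum_i (-1)^i H^i(S_G(K),V_\mu^\vee) = \sum_{(P,w)} \pm E_{P,w}(\mu)^K \,, \]
where the sum is over the pairs for which $\nu = \nu_{P,w}(\mu+\rho)$ lies in the positive chamber of $\fa_M$. Here $E_{P,w}(\mu)$ is a direct sum of normalized inductions $\Ind_{P(\Af)}^{G(\Af)} (\pi_f \otimes e^\nu)$, with each $\pi$ a unitary cuspidal representation of $M$ that is trivial on $A_M(\RR)^+$. The dimension of $E_{P,w}(\mu)^K$ is bounded by a polynomial in $|\mu|$.
\end{prop}
\begin{proof}
By \cite[Theorem 19 and \S 7.7]{Fra98}, the left side is a signed sum over these pairs of inductions of the alternating cohomology of the discrete spectrum of $M$, with coefficients of highest weight $w\cdot\mu^*$. See also \cite[\S 5]{Gul19}. This weight is regular for $M$, so only cuspidal representations contribute \cite{LS04}. If $M(\RR)/A_M(\RR)^+$ has discrete series, they contribute in a single degree. Otherwise, their Euler characteristics vanish \cite[Theorem III.5.1]{BW00}. The dimension bound holds because cuspidal cohomology embeds in the cohomology of the locally symmetric spaces of $M$.
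\end{proof}

\begin{thm} \label{thm:finite}
The eigenvariety $\EE$ has finitely many rational components.
\end{thm}
\begin{proof}
By Lemma \ref{lem:fixedf}, it suffices to find finitely many $f \in \HH$ such that every rational component $\CC$ has $\Theta_\CC(f,\cdot) \ne 0$ for one of them.

The linear maps $\nu_{P,w} \colon X \otimes \RR \to \fa_M$ are surjective. For fixed $P$ they are distinct, since the pointwise stabilizer of $\fa_M$ in $W$ is $W_M$. So we can choose a regular and general weight $\mu'$ such that, for each $P$, the vectors $\nu_{P,w}(\mu')$ are distinct. Let $\PP$ be the set of pairs $\iota=(P,w)$ for which $\nu_\iota = \nu_{P,w}(\mu')$ lies in the positive chamber of $\fa_M$. The vectors $\nu_\iota$, $\iota \in \PP$, are dominant and distinct. The pair $(G,1)$ is included, with $\nu_\iota=0$.

Choose a prime $\ell \ne p$ such that $G_{\QQ_\ell}$ is split and $K_\ell$ is hyperspecial. If $\pi$ contributes to $E_\iota(\mu)^K$, then its central character restricted to $A_M$ factors through a finite group that depends only on $K$. Choose a cocharacter $\eta_\iota \in 2X_*(A_M)$ that is a positive multiple of $\nu_\iota$, and that is so divisible that these characters are trivial on $\eta_\iota(\ell) \in A_M(\QQ_\ell)$. Let $f_\iota$ be the spherical Hecke operator at $\ell$ whose eigenvalue on the principal series induced from an unramified character $\vartheta$ is
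\[ \sum_{\eta \in W\eta_\iota} \vartheta(\eta(\ell^{-1})) \,. \]
A power of $\ell$ times $f_\iota$ lies in $\HH$. We claim that these operators suffice.

Let $\CC$ be a rational component, and let $\mu_n = \mu_0 + k_n\mu'$ be as in Lemma \ref{lem:deep}, where $k_n=(p-1)p^n$. For large $n$, Proposition \ref{prop:franke} applies to $\mu_n$, and the pairs that appear in it are exactly those in $\PP$. Let $d_{\iota,n} \ge 0$ be the total multiplicity in $E_\iota(\mu_n)^K$ of the classical triples that belong to $\CC$. These numbers are not all zero. Passing to a subsequence, we may assume that the set of $\iota$ with $d_{\iota,n}>0$ is independent of $n$. Choose $\iota$ in this set so that $\ang{\nu_\iota,\nu_\iota}$ is maximal.

Now expand $\Theta_\CC(f_\iota,\chi_{\mu_n})$ as a sum over $\iota' \in \PP$ and $\eta \in W\eta_\iota$. In the term with $\iota'=\iota$ and $\eta=\eta_\iota$, all of the representations $\pi$ contribute the same value, by our choice of $\eta_\iota$. So this term has absolute value
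\[ d_{\iota,n}\,\ell^{k_n\ang{\nu_\iota,\eta_\iota}+O(1)} \,. \]
The Satake parameters of unitary representations are bounded, so every other term has absolute value at most $d_{\iota',n}\,\ell^{k_n\ang{\nu_{\iota'},\eta}+O(1)}$.

If $d_{\iota',n}>0$, then $\ang{\nu_{\iota'},\eta} \le \ang{\nu_\iota,\eta_\iota}$ by the Cauchy--Schwarz inequality. When $\nu_\iota=0$, there are no other terms. When $\nu_\iota \ne 0$, equality forces $\eta$ to be a positive multiple of $\nu_{\iota'}$, and $\nu_{\iota'}$ to have the same length as $\nu_\iota$. Then $\eta$ is dominant, so $\eta=\eta_\iota$ and $\iota'=\iota$. Since the $d_{\iota',n}$ grow polynomially in $k_n$, the first term dominates. Hence $\Theta_\CC(f_\iota,\chi_{\mu_n}) \ne 0$ for some $n$.
\end{proof}

\subsection{Varying the level}

In this section, we assume that $G$ is anisotropic. Fix a finite set of primes $S$ not containing $p$, and a level $\prod_\ell K_\ell$ that is hyperspecial outside $S$ and whose arithmetic subgroups are torsionfree. Let $\mathcal{N}$ be the set of squarefree products of primes $\ell \notin S$ at which $G$ splits, and fix an embedding $\Qb \to \Qb_\ell$ for each such prime. For $n \in \mathcal{N}$, let $K(n)$ be obtained by replacing $K_\ell$ with an Iwahori subgroup for each $\ell \mid n$.

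We call an automorphic representation \emph{semistable} if it contributes to the cohomology of $S_G(K(n))$ in regular weight for some $n \in \mathcal{N}$. For each $\ell \mid n$, it then gives at least one classical triple for the $\ell$-adic eigenvariety of tame level $K(n)^\ell$. Two semistable representations are \emph{adjacent} if, for some $n$ and some $\ell \mid n$, they give triples in the same rational component.

\begin{cor} \label{cor:level}
There is a finite set of automorphic representations such that every semistable representation is joined to one of them by a chain of adjacent representations.
\end{cor}
\begin{proof}
Let $\pi$ be semistable of level $n$, and let $\ell \mid n$. Apply Lemma \ref{lem:deep}, with $\ell$ in place of $p$, to a rational component containing a triple of $\pi$. We obtain classical triples $(\mu,\theta,\psi)$ of Iwahori level, with $\mu$ arbitrarily regular, such that $\delta=\mu\psi$ satisfies $|\delta(t)|_\ell \ge c$ for a fixed $t \in T^{++}$.

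Some companion point of each triple lies on the eigenvariety, so $|\delta|_\ell \le 1$ on $T^+$. Every element of $T^+$ divides a power of $t$. Hence the valuation of $\delta$ at any fixed element of $T(\QQ_\ell)$ stays bounded, and
\[ v_\ell(\psi(\alpha^\vee(\ell))) = -\ang{\mu,\alpha^\vee}+O(1) \qquad (\alpha \in \Phi^+) \,. \]
When $\mu$ is sufficiently regular, the unramified principal series with exponent $\psi$ is therefore irreducible \cite[Proposition 3.5]{Cas80}. So $\pi$ is adjacent to a semistable representation of level $n/\ell$.

Repeating this, we reach a representation of level $1$, which also has level $p$. By Theorem \ref{thm:finite}, the representations of level $p$ are joined to finitely many of them.
\end{proof}

\end{document}
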